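\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\g{\mathfrak g}
\def\vv{\mathbf 1}
\def\la{\langle}
\def\ra{\rangle}
\def\low{\operatorname{in}}
\def\Aut{\operatorname{Aut}}
\def\pf{\noindent{\bf Proof. }}
\title{\bf Generators and automorphism groups of unitary vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} Let $V$ be a simple unitary vertex operator algebra. Generators and automorphism groups of such algebras have been found one family at a time, as in [DG1] and [DGR] for the fixed point subalgebras of rank one lattice VOAs. We prove that every such $V$ is strongly generated by finitely many vectors. No rationality or growth condition is assumed, and the central charge is arbitrary. It follows that all unitary subalgebras, cosets and reductive orbifolds of $V$ are strongly finitely generated, that unitary subalgebras satisfy the ascending chain condition, and that $\Aut(V)$ is a reductive algebraic group.

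\section{Introduction}

Dong, Griess and Ryba [DGR] found generators for $V_{L_2}^G$, where $L_2$ is the $A_1$ root lattice and $G$ is $Alt_4$, $Sym_4$ or $Alt_5$, and used them to compute $\Aut(V_{L_2}^G)$. Finitely many generators suffice there because the invariants of $G$ on binary forms are finitely generated. In this paper we show that finite generation follows from unitarity alone: {\em every simple unitary VOA is strongly finitely generated} (Theorem \ref{main}). This means that it is spanned by the normally ordered products of finitely many fields and their derivatives.

Much is known about the rational case. The rank one algebras have been classified (see [GR], [CGG], [X]), finite orbifolds preserve $C_2$-cofiniteness [R], and a rational simple unitary VOA is $C_2$-cofinite, hence strongly finitely generated [DRXZ]. For irrational algebras, strong finite generation has been proved by classical invariant theory for reductive orbifolds of free fields, and for orbifolds and cosets of affine algebras at generic level [Lin], [CL]. These arguments need a group or a deformation parameter, and a general unitary subalgebra, even of a lattice VOA, comes with neither. Some hypothesis on $V$ is necessary: the VOAs constructed in [PG] have divergent characters and need infinitely many strong generators.

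The proof is an induction on the central charge. If $V$ needs generators of arbitrarily large weight, the corresponding vector states have a limit on the real line which is a ground state with nonzero energy density. Modular theory turns this state into an embedding of $V$ in a unitary VOA with a Heisenberg tensor factor. Removing the factor lowers the central charge by at least one. We then carry finite generation back to $V$, using the fact that the Weyl algebra is Noetherian.

We rely on three recent preprints [SL], [HT1], [HT2], which identify unitary VOAs with conformal nets. The statements we use are listed in Section 2. Several ideas also have earlier sources. Ground states and their dual nets are studied in [GLW] and [T], and diffeomorphism covariance of dual nets is discussed in [W]. The model for our embedding is the realization of the Virasoro field by a current in [BS]. Lemma \ref{expand} is a form of the expansion of local operators in [FJ]. Limits of functionals built from high weights of $V/C_2(V)$ are used in [DRXZ]. The algebra of lowest terms in Section 3 is an analogue of the algebra that [DGRZ] attaches to a point of the associated variety of a strongly finitely generated VOA.

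Section 2 constructs the embedding. Section 3, which is purely algebraic, proves the main theorem and its consequences. Our references for unitary VOAs and conformal nets are [DL] and [CKLW].

\section{Ground states of unitary vertex operator algebras}

We fix the following notation.

\medskip
\begin{tabular}{ll}
$V$ & A simple unitary VOA, with conformal vector $\omega$ and central charge $c$.\\
$a_k$, $\partial$ & The coefficient of $z^{-k-1}$ in $Y(a,z)$, and the operator $L(-1)$.\\
$\theta$ & The PCT involution. A vector is {\em real} if $\theta$ fixes it.\\
$(\ ,\ )$ & The scalar product, linear in the second variable.\\
$\cH$, $\cH^\infty$ & The Hilbert completion of $V$, and its smooth vectors for $L(0)$.\\
$D_r$ & The disc $|z|<r$.\\
$I'$ & The interval complementary to $I$ in the circle $\R\cup\{\infty\}$.
\end{tabular}
\medskip

For a graded vertex algebra $A$ and $N\ge1$, put
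$$\cN_N(A)=\{v\in A\mid a_kv=0\ \text{ whenever }a\in A_h,\ 1\le h\le N,\ k\ge 2h-1\}.$$
The following theorem is the only result of this section that Section 3 uses.

\begin{thm}\label{miura}
Suppose that $V_n\cap\cN_{n-1}(V)$ contains a nonzero real primary vector for infinitely many $n$. Then there are a simple unitary VOA $\tilde V$ of central charge at most $c$ and an injective vertex algebra homomorphism $\mu:V\to\tilde V$, commuting with $\theta$, such that
$$\mu(\omega)\in\C\vv+J+\tilde V_2,$$
where $J\in\tilde V_1$ is real, $J\ne0$ and $J_0=0$.
\end{thm}

A {\em configuration} is a linear combination $\Phi$ of formal products $a^1(z_1)\cdots a^k(z_k)$, with $a^i\in V$ and distinct $z_i$. We write $\la\Phi\ra$ for the value of the rational vacuum correlation function. A M\"obius transformation acts by $g\cdot a(z)=g'(z)^ha(gz)$ if $a$ is quasi-primary of weight $h$, and by the derivatives of this formula in general. This also defines insertions at $\infty$. Complex conjugation acts antilinearly by $\overline{a(z)}=(\theta a)(\bar z)$. We have $\la g\Phi\ra=\la\Phi\ra$ and $\la\bar\Phi\ra=\overline{\la\Phi\ra}$.

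If the points of $\Phi$ lie in a round disc $D$ of the Riemann sphere, and $r_D$ is the reflection in its boundary, put $\|\Phi\|_D^2=\la(r_D\Phi)\Phi\ra$. For $D=D_1$, unitarity says that $\|\Phi\|_D$ is the norm of $Y(a^1,z_1)\cdots Y(a^k,z_k)\vv$. It follows that $\|\Phi\|_D$ decreases as $D$ grows, that $\|u(0)\|_{D_r}=r^{-j}\|u\|$ for $u\in V_j$, and that
$$|\la\Psi\Phi\ra|\le\|\Psi\|_{D^c}\|\Phi\|_D$$
when $\Psi$ lies in the complementary disc $D^c$.

We realize $\cH$ as the completion belonging to the upper half-plane. A configuration there is a vector of $\cH^\infty$, and $(\Phi,\Psi)=\la\bar\Phi\Psi\ra$. The smeared fields $a(f)=\int f(y)a(y)\,dy$ are boundary values on $\R$, with formal adjoints $a(f)^\dagger=(\theta a)(\bar f)$. Put $T(f)=-\omega(f)/2\pi$. Then $P=T(1)\ge0$ generates the translations, and we put $\alpha_s=\operatorname{Ad}e^{isP}$.

A M\"obius covariant net is always assumed to have a unique vacuum, and a {\em conformal net} is a diffeomorphism covariant one. We use their standard properties freely: the Reeh--Schlieder and Bisognano--Wichmann theorems, Haag duality, additivity, and the fact that the local algebras are type III factors. We also need four results.

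\begin{itemize}
\item[(F1)] [SL, Theorem 1.1]. Every simple unitary VOA is strongly local. Thus the smeared fields of $V$ satisfy polynomial energy bounds, preserve $\cH^\infty$, and generate a conformal net $\cA$. This net has the split property [MTW].
\item[(F2)] [HT1, Theorems A and B], [HT2, Theorem B]. The $L(0)$-eigenspaces of a conformal net are finite dimensional. Their sum is a simple unitary VOA whose smeared fields generate the net and whose Virasoro algebra integrates to the given action of diffeomorphisms. The VOA obtained from $\cA$ is $V$.
\item[(F3)] [HT2, Theorem A and Appendix A]. Let $D'$, $D''$ be round discs with disjoint closures inside a round disc $D$. There is a constant $C$ such that $\|\Phi\Psi\|_D\le C\|\Phi\|_{D'}\|\Psi\|_{D''}$ for all $\Phi$ in $D'$ and $\Psi$ in $D''$.
\item[(F4)] [FH]. If $f\partial_y$ is a smooth nonnegative vector field on the circle, then $T(f)$ is bounded below. If $f$ has compact support in $\R$, then $T(f)\ge-\frac c{48\pi}\int f'^2/f$. If a compactly supported diffeomorphism $\gamma$ of $\R$ carries $\partial_y$ to $g\partial_y$, then its unitary $U$ is a local operator, preserves $\cH^\infty$, and satisfies $UPU^*=P+T(g-1)+\kappa$ there. The constant $\kappa$ is the integral of a local expression in $g$.
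\end{itemize}

Let $\cB$ be any M\"obius covariant net, on a space $\cK$ with $L(0)$-eigenspaces $\cK_j$. For a finite energy vector $u$, the vector $u(z)$, its smeared boundary values and the two-point functions $\la\overline{u(z)}u'(z')\ra$ are still defined, since they depend only on the representation of the M\"obius group.

\begin{lem}\label{expand}
Let $\Delta$ be the vacuum modular operator of $\cB(I)$, where $I=(-r,r)$, and let $\xi$ lie in the domain of $\Delta^{1/4}$. There are $\xi_j\in\cK_j$ with $\sum_jr^{-2j}\|\xi_j\|^2=\|\Delta^{1/4}\xi\|^2$ such that the following hold for $z,z'$ in the upper half-plane outside $\bar D_r$.

\noindent(i) $(u(z),\xi)=\sum_j\la\overline{u(z)}\,\xi_j(0)\ra$ for every finite energy vector $u$.

\noindent(ii) Suppose that $\cB=\cA$ and $\xi=X\vv$, where $X$ lies in $\cA(I)$ or is a polynomial in fields smeared in $I$. Then $(a(z),Xb(z'))=\sum_j\la\overline{a(z)}\,b(z')\,\xi_j(0)\ra$ for $a,b\in V$.
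\end{lem}

\pf Let $g$ be the rotation through a right angle about $\pm r$ that maps $D_r$ onto the upper half-plane. The subspaces $g\cdot\cK_j(0)$ form an orthogonal decomposition of $\cK$. Define $\xi_j$ by $\Delta^{1/4}\xi=\sum g\cdot\xi_j(0)$.

Let $\Psi$ be $u(z)$ or, if $\cB=\cA$, any configuration in the upper half-plane outside $\bar D_r$. The modular group is the M\"obius flow fixing $\pm r$. Continuing the orbit of $\Psi$ analytically gives $\Delta^{-1/4}\Psi=g^{-1}\Psi$. Hence
\begin{equation}\label{e1}
(\Psi,\xi)=(g^{-1}\Psi,\Delta^{1/4}\xi)=\sum_j\la(g\bar\Psi)(g\cdot\xi_j(0))\ra=\sum_j\la\bar\Psi\,\xi_j(0)\ra .
\end{equation}
This proves (i).

The right side of (ii) is holomorphic in $z'$ for $|z'|>r$, $z'\ne\bar z$. For $z'$ in the lower half-plane it equals $(a(z)\overline{b(z')},X\vv)$, by \eqref{e1}. Smear it with a test function $f$ on $\R\setminus\bar I$. The result is $(b(f)^\dagger a(z),X\vv)$, which equals $(a(z),Xb(f)\vv)$ by locality. So the two sides of (ii) have the same boundary values on $\R\setminus\bar I$, and they coincide. \qed

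\medskip
From now on we assume the hypothesis of Theorem \ref{miura}. Let $v_n\in V_n\cap\cN_{n-1}(V)$ be real primary unit vectors, where $n$ runs through an infinite set. Put $\ell=\sqrt n$ and
$$\psi_n=(2\ell)^nv_n(i\ell),\qquad N_n(R)=\|\bar\psi_n\psi_n\|_{D_R^c}\quad(R<\ell).$$
Then $\psi_n$ is a unit vector of $\cH$. If $p_{n,j}$ is the functional $u\mapsto\la\bar\psi_n\psi_nu(0)\ra$ on $V_j$, then
\begin{equation}\label{e2}
N_n(R)^2=\sum_jR^{2j}\|p_{n,j}\|^2 .
\end{equation}
Let $g_n(s)$, for $s\in\C$, be the flow of $(1+z^2/n)\partial_z$. It fixes $\pm i\ell$ and the configuration $\bar\psi_n\psi_n$, and it tends to the translation by $s$ as $n\to\infty$. For real $s$ it acts on $\cH$ as $e^{isH_n}$, where $H_n$ is conjugate to $2L(0)/\ell$. The eigenvectors of $H_n$ are insertions at $i\ell$, and $H_n\psi_n=2\ell\psi_n$.

\begin{lem}\label{bound}
For each $R$, the numbers $N_n(R)$ are bounded as $n\to\infty$.
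\end{lem}

\pf Let $\Psi=v_n(iy)v_n(iy')$ with $0<y<y'$. The reflection in the circle $|z|^2=yy'$ exchanges $(2y)^{2n}v_n(-iy)v_n(iy)$ with the same expression in $y'$. Together with dilation invariance, this gives
$$\|\Psi\|^2=(4yy')^{-2n}G(y/y'),\qquad\text{where }G(R^2/n)=N_n(R)^2 .$$
Put $m(\tau)=\tau G'(\tau)/G(\tau)$. Then $m(R^2/n)$ is the mean of $j$, weighted by the terms of \eqref{e2}.

Let $\beta(y)=(1+3y)/(1+y)^3$ and $f(z)=z\beta(-iz)$. The vector field $f\partial_z$ is holomorphic except at $-i$. For real $x$ we have $\operatorname{Im}f(x)=8x^4/(1+x^2)^3\ge0$. By (F4), $T(\operatorname{Im}f)\ge-\kappa$ for some $\kappa>0$, independent of $n$. Since $v_n$ is primary,
$$T(f)\Psi=-i\sum_{z=iy,\,iy'}\bigl(f(z)\partial_z+nf'(z)\bigr)\Psi .$$
The inequality $\operatorname{Im}(\Psi,T(f)\Psi)\ge-\kappa\|\Psi\|^2$ therefore reads
$$\tfrac12m(y/y')\bigl(\beta(y)-\beta(y')\bigr)+n\bigl(y\beta'(y)+y'\beta'(y')\bigr)\le\kappa .$$
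Take $y\le1/4$ and $y'=1/y$. Then $\beta(y)-\beta(y')\ge1/2$, and $y\beta'(y)=y'\beta'(y')=-6y^2/(1+y)^4$. Hence $m(\tau)\le4\kappa+48n\tau$ for $\tau\le1/16$. For large $n$, the terms of \eqref{e2} with $j\le8\kappa+96R^2$ thus contribute at least half of the sum.

Fix $u\in V$ and put $\Phi=g_n(iR/2)\cdot u(0)$. Then
$$|\la\bar\psi_n\psi_nu(0)\ra|^2=|(\psi_n,\Phi\psi_n)|^2\le\la\bar\psi_n\psi_n\bar\Phi\Phi\ra\le N_n(R)\,\|\bar\Phi\Phi\|_{D_R}.$$
The last norm converges as $n\to\infty$. Applying this to bases of the finitely many spaces $V_j$ above gives $N_n(R)^2\le CN_n(R)$. \qed

\medskip
Let $\mathfrak A$ be the union of the algebras $\cA(I)$ over bounded intervals $I$. Let $\rho$ be a representation of $\mathfrak A$ on a separable Hilbert space that is normal on each $\cA(I)$. Since $\cA(I)$ is a type III factor, $\rho=\operatorname{Ad}W$ on $\cA(I)$ for a unitary $W$. For quasi-primary $a$ and $f$ supported in $I$, we define the closed operator
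$$\rho(a(f))=W\bigl(a(f)^\dagger\bigr)^*W^*,$$
where $a(f)^\dagger$ has domain $\cH^\infty$. It is affiliated with $\rho(\cA(I))$ and does not depend on the choices. For real $f$, the operator $\rho(T(f))$ is self-adjoint.

Fix a basis $\mathcal Q$ of the quasi-primary vectors of positive weight that consists of real homogeneous vectors and contains $\omega$. Fix a real $\delta_1\in C_c^\infty(-1,1)$ of integral 1, and put $\delta_r(y)=r^{-1}\delta_1(y/r)$.

\begin{prop}\label{ground}
There is such a representation $\rho$, on a space $\cK$ with a cyclic unit vector $\Omega$, in which the translations are implemented by a group $e^{isP}$ with $P\ge0$ and $\ker P=\C\Omega$, and in which the following hold for every $a\in\mathcal Q$, of weight $h$.

\noindent(i) The vector $\xi_a(f)=\rho(a(f))\Omega$ is defined for all $f\in C_c^\infty(\R)$, and $\xi_a$ is a distribution. If $f$ is real and supported in $I$, then $\xi_a(f)$ is a limit of vectors $\rho(x)\Omega$ with $x=x^*\in\cA(I)$.

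\noindent(ii) $\|\xi_a(\delta_r)\|=o(r^{-h-1})$ as $r=2^{-k}\to0$.

\noindent(iii) $(\Omega,\xi_\omega(\delta_1))\ne0$.
\end{prop}

\pf {\em The limit state.} Put $\varphi_n(X)=(\psi_n,X\psi_n)$. For $X$ as in Lemma \ref{expand}(ii) and large $n$, Lemmas \ref{expand} and \ref{bound} give
\begin{equation}\label{e3}
|\varphi_n(X)|\le N_n(r)\|\Delta^{1/4}X\vv\|\le C_r\|X\vv\|^{1/2}\|X^\dagger\vv\|^{1/2}.
\end{equation}
By \eqref{e2} we may pass to a subsequence along which every $p_{n,j}$ converges. By Lemma \ref{expand}(ii), the $\varphi_n$ then converge on $\mathfrak A$ to a state $\varphi$. It satisfies \eqref{e3}, so it is normal on each $\cA(I)$.

Let $x\in\cA(-r,r)$. The operators $e^{isH_n}xe^{-isH_n}$ and their adjoints converge strongly to $\alpha_s(x)$ and its adjoint, inside a fixed local algebra. By \eqref{e3}, $\varphi$ is translation invariant, and
\begin{equation}\label{e4}
\varphi(x^*\alpha_s(x))=\lim_n\,(x\psi_n,e^{is(H_n-2\ell)}x\psi_n).
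\end{equation}

{\em Positivity of the energy.} Fix $\epsilon>0$, and let $E_n$ be the spectral projection of $H_n-2\ell$ for $(-\infty,-\epsilon)$. We claim that $E_nx\psi_n\to0$. Let $x_j\in V_j$ be the vectors attached to $x\vv$ by Lemma \ref{expand}, so that $\|x_j\|\le r^j\|x\|$. Let $w$ be an eigenvector of $H_n$ in the range of $E_n$. Its eigenvalue is $2m/\ell$ with $n-m>\epsilon\ell/2$, and
$$(w,x\psi_n)=\sum_j\la\bar w\,\psi_n\,x_j(0)\ra .$$
Move $i\ell$ to $0$ and $-i\ell$ to $\infty$. The $j$-th term becomes a sum of matrix coefficients of vectors $u_kv_n\in V_m$, where $u$ has some weight $h\le j$ and $k=h+n-m-1$. If $j\le\epsilon\ell/2$, then $h<n$ and $k\ge2h$. These terms vanish because $v_n\in\cN_{n-1}(V)$.

For the other terms put $\Phi_j=g_n(4ir)\cdot x_j(0)$. Invariance under $g_n(4ir)$ gives
$$\la\bar w\,\psi_n\,x_j(0)\ra=e^{-8r(n-m)/\ell}\,(w,\Phi_j\psi_n).$$
Hence $\|E_nx\psi_n\|\le\sum_{j>\epsilon\ell/2}\|\Phi_j\psi_n\|$. For large $n$, the map $g_n(4ir)$ sends $D_{2r}$ into the disc $D'$ with center $4ir$ and radius $3r$. By (F3) and Lemma \ref{bound},
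$$\|\Phi_j\psi_n\|^2\le N_n(8r)\|\bar\Phi_j\Phi_j\|_{D_{8r}}\le C\|\Phi_j\|_{D'}^2\le C\|x_j(0)\|_{D_{2r}}^2\le C4^{-j}\|x\|^2,$$
with $C$ independent of $j$ and $n$. This proves the claim. By \eqref{e4} and L\'evy's continuity theorem, the generator $P$ of the translations is nonnegative in the GNS representation $(\rho,\Omega)$ of $\varphi$.

{\em Moments.} Let $X_{a,f}$ be the closure of $a(f)$. By \eqref{e3} and lower semicontinuity,
\begin{equation}\label{e5}
\varphi(X_{a,f}^*X_{a,f})\le C_r\|a(f)^\dagger a(f)\vv\|
\end{equation}
for $f$ supported in $(-r,r)$. The right side is $O(t^{-2h})$ for $f=\delta_t$ with $t\le1$. It grows polynomially in $k$ for $f_k=\chi e^{i\pi ky}$, where $\chi\in C_c^\infty(-1,1)$ equals 1 near 0. Also $\varphi_n(\omega(y))=-4n^2/(y^2+n)^2\to-4$. Since the second moments are bounded, $\varphi(\omega(\delta_1))=-4$.

{\em Disintegration.} Let $\mathcal Z$ be the algebra of translation invariant elements in the center of $\rho(\mathfrak A)''$. By locality it contains the weak limits of the translation averages of local operators, so $\ker P$ is the closure of $\mathcal Z\Omega$. Decompose the representation as a direct integral over $\mathcal Z$. In almost every fibre, $\Omega$ is cyclic, $P\ge0$ and $\ker P=\C\Omega$. Almost every fibre is locally normal, by the split property [KLM, Appendix C].

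Choose a countable set $\mathcal F$ of real test functions that contains the $\delta_{2^{-k}}$ and a dense subset of the real test functions on each interval. By \eqref{e5}, the following hold in almost every fibre, for every $a\in\mathcal Q$ and a suitable $s=s(a)$. The vector $\Omega$ lies in the domain of $\rho(X_{a,f})=WX_{a,f}W^*$ for $f\in\mathcal F$ and for $f=f_k$, and
$$\sum_{k\in\mathbb Z}(1+|k|)^{-s}\|\xi_a(f_k)\|^2<\infty,\qquad\sum_{r=2^{-k},\,k\ge0}r^{2h+1}\|\xi_a(\delta_r)\|^2<\infty .$$
Condition (iii) holds on a set of positive measure. Choose a fibre with all these properties.

The second sum gives (ii). The first sum, with Fourier series and a partition of unity, shows that $\xi_a$ is defined everywhere and is a distribution. For $f\in\mathcal F$, let $e$ be the spectral projection of $|X_{a,f}|$ for $[0,t]$. The bounded self-adjoint operators $x=eX_{a,f}e$ satisfy $\rho(x)\Omega\to\xi_a(f)$ as $t\to\infty$. The rest of (i) follows by continuity. \qed

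\medskip
Let $\cM(y)$ be the von Neumann algebra generated by the $\rho(\cA(I))$ with $I\subset(y,\infty)$. Since $P\ge0$, the Reeh--Schlieder argument shows that $\Omega$ is cyclic for every $\rho(\cA(I))$. By Borchers' theorem [Bo], $\cM(1)\subset\cM(0)$ is a standard half-sided modular inclusion. By [GLW, Section 1] it determines a M\"obius covariant net $\cB$ on $\cK$, the {\em dual net}. Its vacuum is $\Omega$, its translations are the $e^{isP}$, and
$$\cB(y,y')=\cM(y)\cap\cM(y')'\supset\rho(\cA(y,y')).$$

Let $\cD(I)$ be the space of vectors $x\Omega$, where $x$ is smooth in norm under the M\"obius group and lies in $\cB(I_0)$ for some $I_0$ with $\bar I_0\subset I$. It is dense in the Fr\'echet space $\cK^\infty$. Indeed, suppose that a continuous functional $\eta$ vanishes on it. The function $\eta(e^{isL(0)}x\Omega)$ has no negative Fourier modes and vanishes for small $s$, so it vanishes identically. Thus each component of $\eta$ is orthogonal to $\cD(I)$, and $\eta=0$.

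\begin{lem}\label{vector}
For $a\in\mathcal Q$ of weight $h$ there is a vector $\mu(a)\in\cK_0\oplus\dots\oplus\cK_h$ such that $\xi_a(f)=\mu(a)(f)\Omega$ for all $f$.
\end{lem}

\pf Let $f$ be real and supported in $(-r,r)$. By Proposition \ref{ground}(i), the Tomita operator of $\cB(-r,r)$ fixes $\xi_a(f)$. Lemma \ref{expand} therefore gives $\xi_j(f)\in\cK_j$ with $\|\xi_j(f)\|\le r^j\|\xi_a(f)\|$.

For homogeneous $u$, the terms of Lemma \ref{expand}(i) are multiples of distinct powers of $\bar z$, and the $j$-th term is nonzero for $u=\xi_j\ne0$. So that formula, for large $z$, determines the $\xi_j(f)$. They are therefore independent of $r$ and define distributions $\xi_j(y)$. Translation covariance gives $\xi_0'=0$ and $\xi_j'=\partial\xi_{j-1}$. Hence
$$\xi_j(y)=\sum_{k=0}^j\frac{y^k}{k!}\partial^kw_{j-k}$$
for some $w_j\in\cK_j$. Now $w_j=\lim_{r\to0}\xi_j(\delta_r)$, which is zero for $j>h$ by Proposition \ref{ground}(ii). Put $\mu(a)=\sum w_j$. The vectors $\xi_a(f)$ and $\mu(a)(f)\Omega$ have the same scalar products with all $u(z)$ for large $z$, so they are equal. \qed

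\begin{lem}\label{pbound}
Let $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1/2$. There is a constant $C$ such that $\rho(T(\chi))\le P+C$ as quadratic forms on $\cK^\infty$.
\end{lem}

\pf Choose a test function $f\ge0$ with $\int f/(1+f)=\int\chi/(1-\chi)$. For large $R$ put $g(y)=1-\chi(y)+f(y-R)$. Then $\int(1/g-1)=0$, so a compactly supported diffeomorphism carries $\partial_y$ to $g\partial_y$. Let $U$ and $\kappa$ be as in (F4), and put $X=T(g-1)+\kappa$. The constant $\kappa$ does not depend on $R$.

The local unitaries $u_s=U\alpha_s(U^*)$ satisfy
\begin{equation}\label{e6}
\frac d{ds}u_s^*\eta=-i\alpha_s(X)u_s^*\eta\qquad(\eta\in\cH^\infty).
\end{equation}
Let $I_0$ be a bounded interval to the left of the support of $\chi$, and let $\zeta=x\Omega\in\cD(I_0)$. For small $s$ the vector $\rho(\alpha_s(X))\zeta=x\rho(\alpha_s(X))\Omega$ is defined and continuous in $s$. Pairing \eqref{e6} with $W^*\zeta$ gives
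$$\rho(u_s)\zeta=\zeta+i\int_0^s\rho(u_t)\rho(\alpha_t(X))\zeta\,dt .$$
Since $\rho(U)e^{isP}\rho(U)^*=\rho(u_s)e^{isP}$, the nonnegative operator $\rho(U)P\rho(U)^*$ sends $\zeta$ to $(P+\rho(X))\zeta$. Thus
$$(\zeta,\rho(T(\chi))\zeta)\le(\zeta,P\zeta)+\kappa\|\zeta\|^2+(x^*x\Omega,e^{iRP}\rho(T(f))\Omega).$$
Average over large $R$. As $\ker P=\C\Omega$, the last term becomes $\|\zeta\|^2(\Omega,\rho(T(f))\Omega)$. This proves the inequality on $\cD(I_0)$. It extends to $\cK^\infty$ because the form of the semibounded operator $\rho(T(\chi))$ is closed. \qed

\medskip
Write
$$\mu(\omega)=t\Omega+J+S,\qquad S=\nu+\partial K,$$
where $t\in\R$, $J,K\in\cK_1$, and $\nu\in\cK_2$ is quasi-primary. By Proposition \ref{ground}(iii), $t\ne0$.

\begin{prop}\label{diff}
The net $\cB$ is a conformal net, and its Virasoro field is the field of $\nu$. The zero mode of the field of $J$ vanishes.
\end{prop}

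\pf {\em The fields of $J$, $K$ and $\nu$.} For a finite energy vector $u$ and $f$ supported in $I$, define $u(f)$ on $\cD(I')$ by $u(f)x\Omega=x\,u(f)\Omega$. This definition is linear and M\"obius covariant. Call $u$ {\em tame} if, for every bounded $I$ and every $I_0$ with $\bar I_0\subset I'$, there are $C$ and $s$ such that, for real $f$ supported in $I$, the operator $u(f)$ is symmetric on $\cD(I_0)$ and
$$|(\zeta,u(f)\zeta)|\le C\|f\|_{C^s}\,(\zeta,(L(0)+1)\zeta)\qquad(\zeta\in\cD(I_0)).$$
The form then extends continuously to $\cK^\infty$, and the extension does not depend on $I_0$.

The vector $\mu(\omega)$ is tame. To see this, take $\chi=1/2$ on $I$, with support disjoint from $\bar I_0$. By (F4), the operators $T(\chi\pm f)$ have a common lower bound for $\|f\|_{C^1}\le1/4$. Now use Lemma \ref{pbound} and the fact that $P$ is bounded by a multiple of $L(0)$.

M\"obius transformations preserve bounds of this kind. Using dilations to separate the weights, we see that $J$ and $S$ are tame. For a real M\"obius transformation $g$ we have
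$$g\cdot S(y)=g'(y)^2S(gy)+g''(y)K(gy),$$
and $g''$ has no zeros if $g$ is not affine. Hence $K$ is tame, and then so is $\nu$.

Let $u$ be $J$, $K$ or $\nu$. These are quasi-primary, so by covariance and a partition of unity the forms $u(f)$ are defined for all smooth test functions on the circle. Their Fourier modes shift the eigenvalues of $L(0)$. So the modes are operators on $\bigoplus\cK_j$, bounded by $L(0)+1$ times a polynomial in the index. It follows that $u(f)$ is a continuous operator on $\cK^\infty$, and is essentially self-adjoint for real $f$ by Nelson's commutator theorem. If $f$ is supported in $I$, then $u(f)$ commutes with the smooth operators used to define $\cD(I')$. Its closure is therefore affiliated with $\cB(I)$. Moreover $\rho(\omega(f))$ extends $\mu(\omega)(f)$, since the two agree on $\cD(I')$.

{\em Translations.} Let $x\in\rho(\cA(I))$, and let $f$ be a real test function equal to 1 near $\bar I$. For small $s$, conjugation by $e^{is\rho(T(f))}$ translates $x$ by $s$. Differentiating gives, for $\eta\in\cK^\infty$,
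$$(\mu(\omega)(f)\eta,x\Omega)-(\eta,x\,\mu(\omega)(f)\Omega)=-2\pi(P\eta,x\Omega).$$
The operators $K(f')$, $J(1-f)$ and $\nu(1-f)$ commute with $x$. So we may replace $\mu(\omega)(f)$ by $J(1)+\nu(1)$, which kills $\Omega$. The vectors $x\Omega$ are dense, so $J(1)+\nu(1)=-2\pi P$. Dilations fix $J(1)$ and rescale the other two operators. Hence $J(1)=0$ and $\nu(1)=-2\pi P$. By covariance, the modes $L^\nu(m)$ of $\nu$ on the circle satisfy $L^\nu(m)=L(m)$ for $|m|\le1$.

{\em Diffeomorphisms.} We follow the argument of L\"uscher and Mack. By locality and the energy bounds, the commutator of the field of $\nu$ with itself is a finite sum of fields times derivatives of the delta function. These fields are local with respect to $\cB$, so they are determined by the vectors they create from $\Omega$. Those vectors are
$$L^\nu(-1)\nu=\partial\nu,\quad L^\nu(0)\nu=2\nu,\quad L^\nu(1)\nu=0,\quad L^\nu(2)\nu=\|\nu\|^2\Omega .$$
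Thus the $L^\nu(m)$ form a unitary positive energy representation of the Virasoro algebra, with central charge $2\|\nu\|^2$. It integrates to a projective representation of the diffeomorphism group that extends the M\"obius representation [GW]. Since $e^{i\nu(f)}\in\cB(I)$ for real $f$ supported in $I$, diffeomorphisms supported in $I$ are represented in $\cB(I)$.

By locality, a diffeomorphism that fixes $I$ pointwise acts trivially on $\cB(I)$. A diffeomorphism that preserves $I$ agrees on $I$ with one supported in any given neighborhood of $\bar I$, so it preserves $\cB(I)$. Every diffeomorphism is the product of a M\"obius transformation and one that preserves $I$. Hence $\cB$ is diffeomorphism covariant. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{miura}.} By Proposition \ref{diff} and (F2), $\tilde V=\bigoplus\cK_j$ is a simple unitary VOA with conformal vector $\nu$. Extend $\mu$ from $\mathcal Q$ to a linear map $V\to\tilde V$ with $\mu(\vv)=\Omega$ and $\mu\partial=\partial\mu$. For real $f$ supported in $I$, the Tomita operator of $\cB(I)$ sends $u(f)\Omega$ to $(\theta u)(f)\Omega$ and fixes $\xi_a(f)$. So $\mu$ commutes with $\theta$.

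Fix a bounded interval $I$, and a unitary $W$ with $\rho=\operatorname{Ad}W$ on $\cA(I)$. For $a\in\mathcal Q$ and $f$ supported in $I$, the closed operator $\rho(a(f))$ agrees with $\mu(a)(f)$ on $\cD(I')$. By the energy bounds for $\tilde V$, they agree on $\cK^\infty$. By linearity,
\begin{equation}\label{e7}
(Wa(f)^\dagger\eta,\zeta)=(W\eta,\mu(a)(f)\zeta)\qquad(a\in V,\ \eta\in\cH^\infty,\ \zeta\in\cK^\infty).
\end{equation}
For $F\in C_c^\infty(I^2)$ put $X_F=\iint F(y,y')a(y)b(y')\,dy\,dy'$, and define $\tilde X_F$ in the same way from $\mu(a)$ and $\mu(b)$. Applying \eqref{e7} twice, and using continuity in $F$, we get
\begin{equation}\label{e8}
(WX_F^\dagger\eta,\Omega)=(W\eta,\tilde X_F\Omega).
\end{equation}

Fix $j\in\mathbb Z$, and choose $N>j$ larger than the orders of locality of $(a,b)$ and $(\mu(a),\mu(b))$. Applied to a finite energy vector and smeared in $y'$, the product $(y-y')^Na(y)b(y')$ is a smooth function of $y-y'$. This is because, on the circle, its Fourier coefficients obey the energy bounds and, by locality, vanish outside a range that grows linearly with the total degree. Its Taylor coefficient of order $N-1-j$ is the field of $a_jb$. So for $f$ supported in $I$ there is a sequence of functions $F$, depending only on $N$, $j$ and $f$, along which
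$$X_F^\dagger\eta\to(a_jb)(f)^\dagger\eta\quad(\eta\in V),\qquad\tilde X_F\Omega\to(\mu(a)_j\mu(b))(f)\Omega .$$
Comparing \eqref{e7} and \eqref{e8} gives $\mu(a_jb)=\mu(a)_j\mu(b)$. Thus $\mu$ is a homomorphism, and it is injective because $V$ is simple.

The vectors $J$, $K$ and $\nu$ are real, and $J_0=0$ by Proposition \ref{diff}. The weight zero part of $\mu(\omega)_1\mu(\omega)=2\mu(\omega)$ is $J_1J=2t\Omega$, so $J\ne0$. Finally, $\mu(\omega)_3\mu(\omega)=(c/2)\Omega$ gives $c/2=\|\nu\|^2+6\|K\|^2$. So the central charge $2\|\nu\|^2$ of $\tilde V$ is at most $c$. \qed

\section{Generators and automorphisms of $V$}

\begin{thm}\label{main}
Every simple unitary VOA is strongly finitely generated. So is each of its graded $\theta$-stable vertex subalgebras.
\end{thm}

A graded $\theta$-stable vertex subalgebra of $V$ is called {\em unitary} if it is also stable under $L(1)$. It is then a simple unitary VOA. Its conformal vector is the orthogonal projection of $\omega$, so its central charge is at most $c$. Its commutant is again unitary, and the two central charges add up to $c$ [CKLW, Chapter 5]. Our induction passes through subalgebras that are not stable under $L(1)$, so the first lemma is stated without that assumption.

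\begin{lem}\label{single}
Let $A$ be a graded $\theta$-stable vertex subalgebra of $V$ that is not strongly finitely generated. For infinitely many $n$ there is a real vector $v\in A_n$ that lies in $\cN_{n-1}(A)$ but not in $\cN_n(A)$. If $A=V$, these vectors can be chosen primary.
\end{lem}

\pf Define a bilinear form $B$ on $A_h$, $h\ge1$, by $a_{2h-1}b=B(a,b)\vv$. Since $\|a(z)\|^2=B(\theta a,a)(\bar z-z)^{-2h}$, this form is nondegenerate on every $\theta$-stable subspace. Call $a\in A_h$ {\em reduced} if $B(a,\partial A_{h-1})=0$. Then $A$ is spanned by $\vv$ and the derivatives of reduced vectors. If $a$ is reduced and $b\in A$ has smaller weight, then $\la a(z)b(w)\ra=0$, as one sees by differentiating in $w$.

Let $C_n$ be the span of $\partial A_{n-1}$ and the products $a_{-1}b\in A_n$ with $a,b\in A$ of positive weight. If $C_n=A_n$ for all large $n$, then $A$ is strongly finitely generated [Li]. So for infinitely many $n$ there is a real $v\ne0$ in $A_n$ with $B(v,C_n)=0$. It is reduced. It does not lie in $\cN_n(A)$, since $v_{2n-1}v\ne0$.

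Let $a$ and $b$ be reduced, of weights $h,m\ge1$ with $h+m\le n$. The function $F(z,w)=\la a(z)b(w)v(0)\ra$ is homogeneous of degree $-h-m-n$. Since $b$ is reduced, its pole at $z=0$ has order at most $h+n-m$. Since $a$ is reduced, its pole at $w=0$ has order at most $m+n-h$. A vector $a_jb$ of weight at most $n$ has zero two-point function with $v$, because either its weight is less than $n$ or it lies in $C_n$. So $F$ vanishes at $z=w$ to order at least $n+1-h-m$. Thus
$$z^{h+n-m}w^{m+n-h}F(z,w)$$
is a polynomial of degree $n-h-m$ divisible by $(z-w)^{n+1-h-m}$. Hence $F=0$. By differentiation, the same holds for all $a\in A_h$ and $b\in A_m$.

Now let $a\in A_h$ with $1\le h<n$, and let $k\ge2h-1$. The weight $m$ of $a_kv$ is at most $n-h$. If $m\ge1$, we have just shown that $B(A_m,a_kv)=0$, so $a_kv=0$. If $m=0$, then $a_kv=0$ because $v$ is reduced. So $v\in\cN_{n-1}(A)$.

If $A=V$, the reduced vectors are the quasi-primary ones. For $n\ge3$ we also have $L(k)v=\omega_{k+1}v=0$ for $k\ge2$. \qed

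\medskip
The next lemma takes the place of Hilbert's basis theorem. Let $\g=\bigcup_{l\ge1}\g_l$ be a Lie algebra with an increasing filtration such that $[\g_l,\g_m]\subset\g_{l+m-1}$. Let $M$ be a right $\g$-module generated by a vector $p$. Let $M_l$ be the span of the vectors $px_1\cdots x_k$ with $x_i\in\g_{l_i}$ and $\sum l_i\le l$, so that $M_{-1}=0$. Then $\operatorname{gr}M$ is a commutative algebra, and $x\in\g_l$ acts on it as multiplication by its {\em symbol} $\bar x=px+M_{l-1}$.

\begin{lem}\label{noether}
Let $Z_1\subset Z_2\subset\cdots$ be subspaces of $\g$. Suppose that $\operatorname{gr}M$ is generated by the symbols of the elements of the spaces $Z_1\cap\g_l$, together with finitely many other symbols. Then the chain $MZ_1\subset MZ_2\subset\cdots$ is eventually constant.
\end{lem}

\pf Let the other symbols come from $x_i\in\g_{l_i}$, $1\le i\le s$. Take formal variables $t_i$ of degree $-l_i$, and put $|\alpha|=\sum\alpha_il_i$ for a multi-index $\alpha$. Let $\cP$ be the space of series $\Phi=\sum m_\alpha t^\alpha\in M[[t]]$ such that, for every integer $d$, we have $m_\alpha\in M_{d+|\alpha|}$ for all but finitely many $\alpha$. Let $\cP_d$ consist of those for which this holds for all $\alpha$. These subspaces filter $\cP$, and $\operatorname{gr}\cP=(\operatorname{gr}M)[t]$.

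Put $g=e^{t_1x_1}\cdots e^{t_sx_s}$. For $z\in\g_l$, the coefficient of $t^\alpha$ in $gzg^{-1}$ lies in $\g_{l+|\alpha|-\sum\alpha_i}$. Hence right multiplication by $gzg^{-1}$ maps $\cP_d$ to $\cP_{d+l}$ and induces multiplication by $\bar z$. For the same reason, the operator
$$\nabla_i\Phi=\Bigl(\frac\partial{\partial t_i}(\Phi g)\Bigr)g^{-1}$$
maps $\cP_d$ to $\cP_{d+l_i}$ and induces $\partial/\partial t_i+\bar x_i$.

Define
$$\cP^N=\{\Phi\in\cP\mid\text{all coefficients of }\Phi g\text{ lie in }MZ_N\}.$$
This space is stable under the $t_i$ and the $\nabla_i$. It contains $\cP gzg^{-1}$ for every $z\in Z_N$. So $\operatorname{gr}\cP^N$ contains $\mathfrak z[t]$, where $\mathfrak z$ is the ideal of $\operatorname{gr}M$ generated by the symbols from $Z_1$.

The operators $t_i$ and $\partial/\partial t_i+\bar x_i$ make $(\operatorname{gr}M/\mathfrak z)[t]$ a module over the Weyl algebra in $s$ variables, and 1 generates this module. Each $\operatorname{gr}\cP^N/\mathfrak z[t]$ is a submodule. The Weyl algebra is Noetherian, so there is an $N$ such that $\operatorname{gr}\cP^{N'}=\operatorname{gr}\cP^N$ for all $N'\ge N$.

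Let $m\in M$ and $z\in Z_{N'}$. Then $mgzg^{-1}\in\cP^{N'}$. By subtracting finitely many elements of $\cP^N$, we can bring this series into $\cP_{-1}$, where constant terms vanish. The constant term of an element of $\cP^N$ lies in $MZ_N$. Hence $mz\in MZ_N$. \qed

\medskip
For a subspace $U$ of a VOA, let $\low(U)$ be the span of the lowest weight components of the nonzero elements of $U$. If $U$ is finite dimensional, then $\dim\low(U)=\dim U$. If $U$ is a $\theta$-stable vertex subalgebra, then $\low(U)$ is a graded $\theta$-stable vertex subalgebra.

\begin{prop}\label{transfer}
Let $A$ be a graded $\theta$-stable vertex subalgebra of $V$, and let $\tilde V$ be a simple unitary VOA. Let $\iota:A\to\tilde V$ be an injective linear map that preserves the vacuum and whose image $U$ is a $\theta$-stable vertex subalgebra. Suppose that $Y(\iota a,z)\iota b$ and $Y(a,z)b$ have poles of the same order, for all homogeneous $a$ and all $b$ in $A$. If $\low(U)$ is strongly finitely generated, then so is $A$.
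\end{prop}

\pf Let $\g_l$ be the span of the operators $a_k$ on $U$, with $a\in U$ and $0\le k<l$. The commutator formula gives $[\g_l,\g_m]\subset\g_{l+m-1}$. Let $p\in U^*$ take the coefficient of the vacuum, and let $M\subset U^*$ be the right $\g$-module it generates. Then $M$ separates the points of $U$. Indeed, if $u$ has top weight $m\ge1$, then $p((\theta u)_{2m-1}u)\ne0$.

For $k\ge0$, let $\sigma_k(a)\in M_{k+1}/M_k$ be the symbol of $a_k$, and put $\sigma_{-1}(a)=p(a)$. We have $pa_{-1}=p(a)p$, and $pa_j=0$ for $j<-1$. The formula for the modes of a normally ordered product therefore gives
$$\sigma_k(a_{-1}b)=\sum_{j=-1}^k\sigma_j(a)\sigma_{k-1-j}(b).$$
Also $\sigma_k(\partial a)=0$, and $\sigma_k(a)=0$ if $a$ has no component of weight at most $k+1$.

Choose $e^1,\dots,e^r\in U$ whose lowest components strongly generate $\low(U)$. Up to components of arbitrarily high weight, every element of $U$ is a linear combination of normally ordered products of derivatives of the $e^i$. Hence the $\sigma_k(e^i)$ generate $\operatorname{gr}M$.

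Let $Z_N$ be the span of the operators $(\iota a)_k$ with $a\in A_h$, $1\le h\le N$ and $k\ge2h-1$. For large $N$ it contains all but finitely many of the $e^i_k$ with $k\ge0$. By Lemma \ref{noether}, the chain $MZ_N$ is eventually constant. Since $M$ separates points, the annihilator of $MZ_N$ in $U$ is the common kernel of $Z_N$. By the hypothesis on poles, this is $\iota\cN_N(A)$. So the chain $\cN_N(A)$ is eventually constant, and Lemma \ref{single} shows that $A$ is strongly finitely generated. \qed

\begin{lem}\label{flow}
Let $A$ be a graded $\theta$-stable vertex subalgebra of $V$. There is a unitary subalgebra $A^\infty$ of $V$, containing $A_1$, such that $A$ is strongly finitely generated if $A^\infty$ is.
\end{lem}

\pf We use Zhu's change of variable [Z]; see also [DGRZ, Lemma 2.2]. There is an invertible operator
$$\Lambda=1-\tfrac12L(1)+(\text{terms lowering the weight by at least }2)$$
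on $V$ that fixes $\vv$, commutes with $\theta$, and satisfies
$$Y(\Lambda a,z)\Lambda b=\Lambda\,Y(e^{zL(0)}a,e^z-1)b .$$
Thus $\Lambda A$ is a $\theta$-stable vertex subalgebra, and $\iota=\Lambda$ satisfies the hypotheses of Proposition \ref{transfer}. Put $A'=\low(\Lambda A)$. If $A'$ is strongly finitely generated, then so is $A$. Since $L(1)V_1=0$, we have $A_1\subset A'$.

Put $E_n=\Lambda A_{\le n}\subset V_{\le n}$. Then $\low(E_n)\subset A'_{\le n}$, so
\begin{equation}\label{e9}
\dim A_{\le n}\le\dim A'_{\le n}.
\end{equation}
Suppose that equality holds for all $n\le N$. For these $n$ we have $\low(E_n)=A'_{\le n}$, so $A'_n=E_n\cap V_n$. The weight $n$ components of elements of $E_n$ lie in $A_n$. Hence $A'_n\subset A_n$, and the two spaces have the same dimension. It follows that $A'_{\le N}=A_{\le N}=E_N$. So $\Lambda$ preserves $A_{\le N}$. Taking components one weight lower, we see that $L(1)$ does too.

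Now put $A^{(0)}=A$ and $A^{(k+1)}=(A^{(k)})'$. By \eqref{e9}, the numbers $\dim A^{(k)}_{\le n}$ increase with $k$, and they are at most $\dim V_{\le n}$. By the previous paragraph, each $A^{(k)}_{\le N}$ is eventually independent of $k$ and stable under $L(1)$. The union of these limits is a unitary subalgebra $A^\infty$ containing $A_1$.

Suppose that $A^\infty$ is strongly finitely generated. For large $k$, the algebra $A^{(k)}$ contains its generators, so $A^\infty\subset A^{(k)}$. By \eqref{e9}, $\dim A^{(k)}_{\le n}\le\dim A^\infty_{\le n}$ for all $n$. Hence $A^{(k)}=A^\infty$. Applying Proposition \ref{transfer} $k$ times, we conclude that $A$ is strongly finitely generated. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Suppose that the first assertion is false. Choose a counterexample $V$ for which the integer part of $c$ is least. By Lemma \ref{single}, $V$ satisfies the hypothesis of Theorem \ref{miura}. Let $\mu$, $\tilde V$ and $J$ be as in that theorem.

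Put $A=\low(\mu V)$. It contains $J$, which is the lowest component of $\mu(\omega)$ minus a multiple of the vacuum. Let $A^\infty\subset\tilde V$ be given by Lemma \ref{flow}. It is a simple unitary VOA of central charge at most $c$, and it contains $J$.

The real vector $J$ generates a unitary Heisenberg subalgebra $M(1)$ of central charge 1. Since $J_0=0$, the representation theory of the Heisenberg algebra gives
$$A^\infty\cong M(1)\otimes B,$$
where $B$ is the commutant of $M(1)$ in $A^\infty$. Now $B$ is a simple unitary VOA, possibly $\C$, of central charge at most $c-1$. By the choice of $V$, it is strongly finitely generated, and hence so is $A^\infty$. By Lemma \ref{flow}, $A$ is strongly finitely generated. By Proposition \ref{transfer} with $\iota=\mu$, so is $V$. This is a contradiction.

The second assertion follows from the first and Lemma \ref{flow}. \qed

\begin{cor}
Let $V$ be a simple unitary VOA.

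\noindent(i) Every unitary subalgebra of $V$, and in particular the commutant of one, is strongly finitely generated. Every ascending chain of unitary subalgebras is eventually constant.

\noindent(ii) $\Aut(V)$ is a reductive linear algebraic group. The unitary automorphisms form a compact Lie group, which is a maximal compact subgroup of $\Aut(V)$.

\noindent(iii) $V^G$ is strongly finitely generated for every reductive subgroup $G$ of $\Aut(V)$.

\noindent(iv) $V/C_2(V)$ is a finitely generated algebra, and Zhu's algebra $A(V)$ is finitely generated and Noetherian.

\noindent(v) Every conformal net is generated by finitely many fields, and its M\"obius covariant subnets satisfy the ascending chain condition.
\end{cor}

\pf (i) Apply Theorem \ref{main} to the subalgebra, or to the union of the chain.

(ii) Since $V$ is finitely generated, $\Aut(V)$ is an algebraic subgroup of $GL(V_{\le N})$ for large $N$ [DG2]. An automorphism $g$ preserves the normalized invariant bilinear form $(\theta a,b)$, so its adjoint is the automorphism $\theta g^{-1}\theta$. An algebraic group closed under adjoints is reductive, and its unitary elements form a maximal compact subgroup [M].

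(iii) By (ii), a conjugate of $G$ has a Zariski dense subgroup of unitary automorphisms. The fixed points of that subgroup form a unitary subalgebra.

(iv) Strong generators of $V$ generate the commutative algebra $V/C_2(V)$, which maps onto $\operatorname{gr}A(V)$.

(v) Use (F1), (F2), and the bijection between unitary subalgebras and M\"obius covariant subnets [CKLW, Chapter 7]. \qed

\begin{rem}{\rm The proof gives no bound on the weights of the generators, and no bound in terms of $c$ alone is possible. The lattice VOA spanned by a vector of squared length $2n$ has $c=1$ and needs a generator of weight $n$. Finding explicit generators, as [DGR] does for the $E$-series, remains a separate problem for each algebra.}
\end{rem}

\begin{thebibliography}{DRXZ}
\bibitem[Bo]{Bo} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, {\em Comm. Math. Phys.} 143 (1992).
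\bibitem[BS]{BS} D. Buchholz and H. Schulz-Mirbach, Haag duality in conformal quantum field theory, {\em Rev. Math. Phys.} 2 (1990).
\bibitem[CGG]{CGG} S. Carpi, T. Gaudio and L. Giorgetti, Algebra objects in direct limit completions of compact Lie group duals and the classification of $c=1$ vertex operator algebras, arXiv:2609.00347.
\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, {\em Mem. Amer. Math. Soc.} 254 (2018).
\bibitem[CL]{CL} T. Creutzig and A. Linshaw, Cosets of affine vertex algebras inside larger structures, {\em J. Algebra} 517 (2019).
\bibitem[DG1]{DG1} C. Dong and R. L. Griess Jr., Rank one lattice type vertex operator algebras and their automorphism groups, {\em J. Algebra} 208 (1998).
\bibitem[DG2]{DG2} C. Dong and R. L. Griess Jr., Automorphism groups and derivation algebras of finitely generated vertex operator algebras, {\em Michigan Math. J.} 50 (2002).
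\bibitem[DGR]{DGR} C. Dong, R. L. Griess Jr. and A. Ryba, Rank one lattice type vertex operator algebras and their automorphism groups, II: E-series, {\em J. Algebra} 217 (1999).
\bibitem[DGRZ]{DGRZ} C. Dong, X. Gao, L. Ren and Y. Zhu, Zhu's algebra and $C_2$-cofiniteness of vertex operator algebras, arXiv:2612.50767.
\bibitem[DL]{DL} C. Dong and X. Lin, Unitary vertex operator algebras, {\em J. Algebra} 397 (2014).
\bibitem[DRXZ]{DRXZ} C. Dong, L. Ren, F. Xu and Y. Zhu, The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras, arXiv:2612.44915.
\bibitem[FH]{FH} C. J. Fewster and S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, {\em Rev. Math. Phys.} 17 (2005).
\bibitem[FJ]{FJ} K. Fredenhagen and M. J\"or\ss, Conformal Haag--Kastler nets, pointlike localized fields and the existence of operator product expansions, {\em Comm. Math. Phys.} 176 (1996).
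\bibitem[GLW]{GLW} D. Guido, R. Longo and H.-W. Wiesbrock, Extensions of conformal nets and superselection structures, {\em Comm. Math. Phys.} 192 (1998).
\bibitem[GR]{GR} T. Gannon and B. C. Rayhaun, Classification of rational $c=1$ vertex operator algebras and vertex operator superalgebras, arXiv:2609.00122.
\bibitem[GW]{GW} R. Goodman and N. Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, {\em J. Funct. Anal.} 63 (1985).
\bibitem[HT1]{HT1} A. G. Henriques and J. E. Tener, Every conformal net has an associated unitary VOA, arXiv:2507.20735.
\bibitem[HT2]{HT2} A. G. Henriques and J. E. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.
\bibitem[KLM]{KLM} Y. Kawahigashi, R. Longo and M. M\"uger, Multi-interval subfactors and modularity of representations in conformal field theory, {\em Comm. Math. Phys.} 219 (2001).
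\bibitem[Li]{Li} H. Li, Abelianizing vertex algebras, {\em Comm. Math. Phys.} 259 (2005).
\bibitem[Lin]{Lin} A. Linshaw, Invariant subalgebras of affine vertex algebras, {\em Adv. Math.} 234 (2013).
\bibitem[M]{M} G. D. Mostow, Self-adjoint groups, {\em Ann. of Math.} 62 (1955).
\bibitem[MTW]{MTW} V. Morinelli, Y. Tanimoto and M. Weiner, Conformal covariance and the split property, {\em Comm. Math. Phys.} 357 (2018).
\bibitem[PG]{PG} Arbitrarily large primary gaps in generic bosonic chiral algebras, arXiv:2612.50906.
\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.
\bibitem[SL]{SL} Strong locality and sharp insertion radii for unitary vertex operator algebras, arXiv:2612.34460.
\bibitem[T]{T} Y. Tanimoto, Ground state representations of some non-rational conformal nets, arXiv:1807.11723.
\bibitem[W]{W} M. Weiner, Conformal covariance and related properties of chiral QFT, arXiv:math/0703336.
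\bibitem[X]{X} S. Xu, Classification of strongly rational vertex operator algebras with central and effective central charge one, arXiv:2609.29489.
\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, {\em J. Amer. Math. Soc.} 9 (1996).
\end{thebibliography}

\end{document}
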